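\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\qet}{\mathrm{qet}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\GC}{\mathcal{GC}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\ua}{{\underline{a}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\title{Canonical integrals over cycles with one hub, products of zeta values and graph homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the integral of an arbitrary product of canonical forms over any cycle in the even commutative graph complex whose graphs are trivalent, or trivalent away from one vertex of valence at least five. It is a rational multiple of a product of odd zeta values, and the multiple is given by a quadratic recursion of Korteweg--de Vries type. We deduce that products of arbitrarily many canonical forms detect non-zero graph homology classes, so that exterior algebras of canonical forms of every finite rank embed in graph cohomology. For products of two forms we obtain explicit cycles in explicit degrees, and infinitely many relations in the Lie algebra of graph cohomology.
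\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected graph with $h_G$ loops. Write $\Lambda_G$ for its Laplacian, an $h_G\times h_G$ symmetric matrix which is linear in the edge variables $x_e$, and $\sigma_G$ for the projective simplex on which all $x_e>0$. For odd $a\geq3$ put
\[ \omega^{2a-1}_G=\tr\big((\Lambda_G^{-1}\dd\Lambda_G)^{2a-1}\big)\ . \]
The exterior algebra $\Omega_{\can}$ on the symbols $\omega^{2a-1}$ is the algebra of \emph{canonical forms}. Its monomials are
\[ \omega_{\ua}=\omega^{2a_1-1}\wedge\ldots\wedge\omega^{2a_r-1}\ ,\qquad 3\leq a_1<\ldots<a_r\ \hbox{ odd}. \]
If $G$ has $\deg\omega+1$ edges, the \emph{canonical integral} $I_G(\omega)=\int_{\sigma_G}\omega_G$ converges \cite{Br}.

The graph complex $\GC_2$ is spanned over $\QQ$ by connected simple graphs with all valences $\geq3$, together with an ordering of their edges. Reordering the edges multiplies a graph by the sign of the permutation. The differential $d$ contracts edges, and $G$ has degree $|E_G|-2h_G$. Canonical integrals extend linearly to $\GC_2$. For the wheel with an odd number $n$ of spokes, Brown and Schnetz \cite{BS} proved that
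\begin{equation}\label{wheel}
I_{W_n}(\omega^{2n-1})=n\binom{2n}{n}\zeta(n)\ .
\end{equation}
They deduced that each product of two canonical forms detects a class $\Xi_{m,n}$ in graph homology. Their argument gives neither an explicit cycle nor, in general, its degree, and we know of no such result for three or more factors.

Call $Z\in\GC_2$ a \emph{hub cycle} if $dZ=0$ and each graph in $Z$ either is trivalent, or has exactly one vertex which is not trivalent, of valence at least $5$. The wheels are the simplest examples.

\begin{thm}\label{thm:main}
For every hub cycle $Z$ and every monomial $\omega_{\ua}$,
\[ I_Z(\omega_{\ua})\ \in\ \QQ\,\zeta(a_1)\cdots\zeta(a_r)\ . \]
The rational factor is determined by \eqref{wheel} and the recursion \eqref{rec} below.
\end{thm}

The recursion can be solved far enough to show that many of these integrals are non-zero. This has the following consequence.

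\begin{thm}\label{thm:classes}
Let $r\geq2$, and let $3\leq a_1<\ldots<a_{r-1}$ be odd with $a_1>\binom r2$. For all odd $a_r>2(a_1+\ldots+a_{r-1})$, with at most $r-1$ exceptions, there is a cycle $\Xi_{\ua}\in\GC_2$ such that
\[ [\Xi_{\ua}]\neq0\qquad\hbox{and}\qquad I_{\Xi_{\ua}}(\omega_{\ua})=\zeta(a_1)\cdots\zeta(a_r)\ . \]
Its loop number $g$ satisfies $a_r\leq g\leq a_r+\binom r2$.
\end{thm}

\subsection{Discussion and examples of the recursion}
A \emph{diagram} is a graph with a marked vertex, the \emph{hub}, whose other vertices are trivalent. The edges at the hub are its \emph{hairs}. Let $D(\omega)$ be the sum of all diagrams, weighted by their canonical integrals and taken modulo the IHX relation (Section \ref{sec:rec}). We shall prove that
\begin{equation}\label{rec}
N\,D(\omega)=S\,D(\omega)+\sum D(\omega')\Join D(\omega'')\ .
\end{equation}
Here $N$ counts the vertices not adjacent to the hub, $S$ attaches three hairs to a new vertex, and $\Join$ joins a hair of one diagram to a hair of another. The sum is over the terms $\omega'\otimes\omega''$ of the reduced coproduct for which the $\omega^{2a-1}$ are primitive. Since $S$ and $\Join$ increase $N$, everything is determined by the diagrams with $N=0$, which are the wheels.

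To extract numbers, let $\psi_0,\psi_1,\ldots$ be anticommuting variables and put
\[ \Psi(k)=\sum_{i\geq0}\psi_i\,\frac{k^i}{i!}\ . \]
Summing over ribbon structures sends a diagram to a polynomial in the $\psi_i$, where $\psi_i$ records a boundary component with $i$ hairs. Up to terms with fewer boundary components, $S$ and $\Join$ become
\[ \Psi(k)\mapsto\tfrac13k^3\,\Psi(k)\qquad\hbox{and}\qquad\Psi(k)\Join\Psi(l)=kl\,\Psi(k+l)\ . \]
These are the effects on plane waves of the two terms in the potential Korteweg--de Vries equation $\dot u=\frac13u'''+(u')^2$.

Each coefficient of this polynomial defines a cycle. Let $Z_{j,M}$ be the one given by the coefficient of $\psi_0\psi_1\psi_M$ on diagrams with $N=4j+2$. For odd $m\geq3$ and odd $n\geq2m-1$ we find
\begin{equation}\label{two}
I_{Z_{m-2,\,n-2m+3}}(\omega^{2m-1}\wedge\omega^{2n-1})=\pm\frac{16\,(2m-1)\,(2n)!}{(n-1)!\,(n-2m+3)!}\,\zeta(m)\zeta(n)\ .
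\end{equation}
For instance, $Z_{1,2}$ is a sum of trivalent graphs with six loops, over which $\omega^5\wedge\omega^9$ integrates to $\pm6048000\,\zeta(3)\zeta(5)$.

\subsection{Applications to graph homology}
Brown \cite[Conjecture 2.5]{Br} conjectured that the free Lie algebra on the canonical forms embeds in graph cohomology, with forms of degree $k$ going to graphs with $k+1$ edges. For the primitive forms this concerns degree zero; see \cite{Wil,BPP,PW}. Willwacher \cite{Wil11} has found a counterexample to a strong version of the conjecture. Its linear part, singled out in \cite{BS}, says that the canonical forms themselves embed. Theorem \ref{thm:classes} proves this for subalgebras of every finite rank.

\begin{cor}\label{cor:ext}
For every $p$ there are $p$ generators $\omega^{2a-1}$ with the following property. The forms of positive degree in the exterior algebra which they generate embed in the cohomology of $\GC_2$. A form of degree $k$ goes to a class with $k+1$ edges, and a product of two or more generators goes to a class of positive degree.
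\end{cor}

We do not prove that the whole of $\Omega_{\can}$ embeds. For $r\geq3$ we also do not find the exact degree of $\Xi_{\ua}$. It has the parity of $r-1$, and lies between $k_0-r(r-1)$ and $k_0$, where $k_0=\sum_{i<r}(2a_i-1)$. This interval does not depend on $a_r$. Consequently $H_k(\GC_2)$ is infinite-dimensional for infinitely many even $k$, and for infinitely many odd $k$. By \cite{CGP}, all these classes give top weight cohomology of the moduli stacks of curves.

\subsection{Products of two forms and the Lie bracket}
For $r=2$ there are no exceptions, and the cycles are explicit.

\begin{thm}\label{thm:two}
Let $3\leq m<n$ be odd. Let $j$ be the largest odd integer with $j\leq m-2$ and $3j\leq m+n-5$, and put $M=m+n-3j-3$. Then
\[ 0\neq[Z_{j,M}]\in H_{2j+1}(\GC_2)\qquad\hbox{and}\qquad I_{Z_{j,M}}(\omega^{2m-1}\wedge\omega^{2n-1})\in\QQ^{\times}\zeta(m)\zeta(n)\ . \]
\end{thm}

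Thus a multiple of $Z_{j,M}$ has all the properties asked of $\Xi_{m,n}$ in \cite{BS}. The first cases are listed in Table \ref{tab}.

\begin{table}[h]
\begin{tabular}{c|ccccccc}
$(m,n)$&$(3,5)$&$(3,7)$&$(3,9),(5,7)$&$(3,11)$&$(5,9)$&$(5,11),(7,9)$&$(7,13)$\\ \hline
degree&3&3&3&3&7&7&11\\
loops&6&8&10&12&10&12&14
\end{tabular}
\vspace{0.1in}
\caption{The cycles of Theorem \ref{thm:two}. The pair $(5,9)$ accounts for the known class of degree $7$ with ten loops.}\label{tab}
\end{table}

If $n=2m-1$ the graphs are trivalent. Every linear function on trivalent graphs is a cocycle, so $G\mapsto I_G(\omega^{2m-1}\wedge\omega^{4m-3})$ defines a real cohomology class $y_m$ with $2m$ loops. Let $\sigma_3$ be the cohomology class of the tetrahedron $W_3$.

\begin{cor}\label{cor:rel}
For every odd $m\geq5$ we have $y_m\neq0$ and $[\sigma_3,y_m]=0$.
\end{cor}

So the classes of canonical forms satisfy infinitely many Lie relations. We understand the case $m=5$ to be the counterexample of \cite{Wil11}, which uses computer calculations, and claim no novelty for it.

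\subsection{Strategy of proof and contents}
Section \ref{sec:appl} recalls Brown's Stokes formula, and deduces the applications from two non-vanishing results for integrals. The rest of the paper computes these integrals in four steps.
\begin{enumerate}
\item In Section \ref{sec:rec} we evaluate the Stokes formula on diagrams with one extra hair. This closes it up into the recursion \eqref{rec}.
\item In Section \ref{sec:wheel} we show that a product of canonical forms vanishes on every wheel. This gives the initial condition, and Theorem \ref{thm:main}.
\item In Section \ref{sec:ribbon} we pass to ribbon graphs.
\item In Section \ref{sec:solve} we isolate a coefficient whose leading term is a Vandermonde determinant.
\end{enumerate}
Several tools are borrowed. Cycles built from weight systems go back to Kontsevich \cite{Kon}, and Lemma \ref{lem:slide} is the usual sliding argument for Jacobi diagrams \cite{BN,Vog}. The operation of adding a hair is studied in \cite{KWZ2}. The odd trace and determinant are due to Bernstein and Leites \cite{BL}, and the odd trace was applied to ribbon graphs by Barannikov \cite{Bar}.

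\section{Further applications and their proofs}\label{sec:appl}

\subsection{Cochains and the Stokes formula}
Let $\sC$ be the dual of $\GC_2$. We write its elements as sums of graphs, using the pairing $\langle G,G\rangle=|\Aut\,G|$, and extend scalars to $\RR$ where necessary. Let $|\Gamma|$ denote the number of edges, and let $\sF^g$ be the span of graphs with at least $g$ loops.

The transpose $\delta$ of $d$ splits a vertex in all ways into two vertices joined by a new edge. The operator $\nabla$ adds an edge in all ways. In both cases the new edge comes first, and $\delta^2=\nabla^2=\delta\nabla+\nabla\delta=0$. The product $G\circ G'$ is the sum of all ways of replacing a vertex of $G$ by $G'$ and reattaching its edges. The edges of $G$ come before those of $G'$. The graded commutator of $\circ$ is the Lie bracket. Put
\[ c(\omega)=\sum_G\frac{I_G(\omega)}{|\Aut\,G|}\,G\ ,\qquad\hbox{so that}\qquad\langle Z,c(\omega)\rangle=I_Z(\omega)\ . \]
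We use the following results of \cite[Proposition 4.5, \S6, Theorem 8.5]{Br}.
\begin{enumerate}
\item[(C1)] $I_G(\omega)=0$ if $G$ has a cut vertex, a tadpole, a multiple edge, or a vertex of valence $\leq2$.
\item[(C2)] $\omega_G^{2a-1}=0$ if $h_G<a$. Hence $c(\omega_{\ua})\in\sF^{a_r}$.
\item[(C3)] If $\sum\omega'\otimes\omega''$ is the reduced coproduct of $\omega$, then
\begin{equation}\label{stokes}
(\delta-\nabla)\,c(\omega)=\sum(-1)^{\deg\omega'}\,c(\omega')\circ c(\omega'')\ .
\end{equation}
\end{enumerate}
To fix the signs, orient $\sigma_G$ so that the radial direction followed by $\sigma_G$ gives the orientation of $\RR_{>0}^{E_G}$. If the edges of $G/\gamma$ precede those of $\gamma$, the boundary face $\sigma_{G/\gamma}\times\sigma_\gamma$ then occurs with the sign $(-1)^{|E_{G/\gamma}|}$. Single edges $\gamma$ give the term $\delta$, and their complements give $-\nabla$.

\subsection{Proof of Theorem \ref{thm:classes} and Corollary \ref{cor:ext}}
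We use the descent argument of \cite[\S8]{Br}. Write $c=c(\omega_{\ua})$. Proposition \ref{prop:many} gives a hub cycle $Z$ with $g=a_r+\binom r2$ loops and
\[ I_Z(\omega_{\ua})\in\QQ^\times\zeta(a_1)\cdots\zeta(a_r)\ . \]
It annihilates the images of $\delta$ and $\nabla$, by Proposition \ref{prop:maps}(i). By (C2) and (C3), $(\delta-\nabla)c$ lies in $\sF^{a_r+a_1}$, and $a_r+a_1>g$.

Suppose that $Z=dZ'$, where $Z'$ is a rational chain with $g$ loops. Define $Z_1$ by $\langle Z_1,\Gamma\rangle=\langle Z',\nabla\Gamma\rangle$. It has $g-1$ loops and again annihilates the images of $\delta$ and $\nabla$. Moreover
\[ \langle Z_1,c\rangle=\langle Z',\nabla c\rangle=\langle Z',\delta c\rangle=\langle Z,c\rangle\ . \]
Replace $Z$ by $Z_1$ and repeat. By (C2) the loop number cannot fall below $a_r$, so we reach a cycle which is not a boundary. Rescaling it proves Theorem \ref{thm:classes}.

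For the corollary, choose $a_1>\binom p2$. Then choose each further $a_i$ larger than twice the sum of its predecessors, avoiding the finitely many exceptions attached to subsets of them. Every monomial in these generators gives a non-zero class, by Theorem \ref{thm:classes} or, for a single generator, by \cite{BS}. Distinct monomials have distinct degrees, so the classes are independent, and we may take dual cohomology classes. For $r\geq2$ their degree is at least $\sum_{i<r}(2a_i-1)-r(r-1)>0$. \qed

\subsection{Proof of Theorem \ref{thm:two} and Corollary \ref{cor:rel}}
Let $\sC'\supset\sC$ be the complex of all connected simple graphs, with no condition on valences. It is a graded Lie algebra, and $\delta$, $\nabla$ extend to it as derivations. Write $\partial=\delta-\nabla$. We need three known facts.
\begin{enumerate}
\item[(F1)] The $\delta$-cohomology of $\sC'/\sC$ is spanned by the polygons with $5,9,13,\ldots$ edges \cite[\S3]{Wil}.
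\item[(F2)] $\sC'$ is acyclic for $\partial$ \cite[\S3]{KWZ}.
\item[(F3)] $\nabla$ acts by zero on the $\delta$-cohomology of $\sC$ (\cite{Ziv}, \cite[Corollary 4.4]{WilTri}).
\end{enumerate}
Put $c_a=c(\omega^{2a-1})$ and $c_{a,b}=c(\omega^{2a-1}\wedge\omega^{2b-1})$. By (C3), $\partial c_a=0$ and $\partial c_{a,b}=-[c_a,c_b]$. By (F2), $c_a=\partial\lambda_a$ for some $\lambda_a\in\sC'$. Trees carry no $\delta$-cohomology, so we may take $\lambda_a\in\sF^1$.

The statement about the integral in Theorem \ref{thm:two} is Proposition \ref{prop:two}. To see that $[Z_{j,M}]\neq0$, put $a=j+2$ and $b=m+n-a$. Then $b\geq2a-1$, and the pair $(a,b)$ gives the same cycle $Z_{j,M}$. It has $b+1$ loops, and pairs non-trivially with $c_{a,b}$.

The cochain $c_{a,b}+[\lambda_a,c_b]$ is $\partial$-closed, hence exact by (F2). Since $[\lambda_a,c_b]\in\sF^{b+1}$, the image of $c_{a,b}$ in $\sC'/\sF^{b+1}$ is exact. It has an odd number of edges, so by (F1) it is already exact in $\sC/\sF^{b+1}$. Thus $c_{a,b}=\partial\gamma+c'$ with $\gamma,c'\in\sC$ and $c'\in\sF^{b+1}$. As $\partial c'\in\sF^{a+b}$, the component of $c'$ with $b+1$ loops is a $\delta$-cocycle. Its pairing with $Z_{j,M}$ is $\langle Z_{j,M},c_{a,b}\rangle\neq0$. This proves Theorem \ref{thm:two}.

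Now let $n=2m-1$. The cochain $c_{m,n}$ has $6m-3$ edges, so it lies in $\sF^{2m}$. Its lowest component represents $y_m$, which is non-zero by \eqref{two}. Put $u=[\lambda_3,c_{m,n}]\in\sF^{2m+1}$. Then
\[ \partial u\equiv[c_3,c_{m,n}]\pmod{\sF^{3m}}\ ,\qquad[c_3,c_{m,n}]\in\sF^{2m+3}\ , \]
and $3m>2m+3$ for $m\geq5$. The cochain $u$ has $6m+2$ edges, whereas a graph in $\sC$ with $2m+1$ loops has at most $6m$. By (F1) the lowest component of $u$ is therefore $\delta$-exact, and after subtracting a $\partial$-coboundary we may assume that $u\in\sF^{2m+2}$.

Let $u_0,u_1$ be the components of $u$ with $2m+2$ and $2m+3$ loops. Then $\delta u_0=0$, and the lowest component of $[c_3,c_{m,n}]$ is $\delta u_1-\nabla u_0$. It is $\delta$-exact in $\sC$ by (F1) and (F3). Since $c_3$ is a non-zero multiple of $W_3$, we obtain $[\sigma_3,y_m]=0$. \qed

\subsection{Questions meriting further investigation}

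\subsubsection{The remaining monomials}
The hypothesis $a_1>\binom r2$ arises because the $\psi_i$ anticommute, which forces the boundary components to carry different numbers of hairs. Can another weight system remove it?

\subsubsection{Cusp forms}
The pairs $(3,9)$ and $(5,7)$ share a cycle in Table \ref{tab}. This resembles the depth two relation in weight $12$ which comes from the discriminant cusp form. It would be interesting to find explicit cycles for the cuspidal combinations of canonical forms.

\section{A recursion for diagrams}\label{sec:rec}

\subsection{Basic set-up and notations}

\begin{defn}
A \emph{diagram} is a pair $(G,v)$, where $G$ is a graph with ordered edges and $v$ is a vertex of valence $\geq3$ with no tadpole. All other vertices are trivalent, and $G-v$ is connected. Let $\sD$ be the $\QQ$-span of isomorphism classes of diagrams, modulo the following relations.
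\begin{enumerate}
\item Reordering the edges multiplies a diagram by the sign of the permutation.
\item A diagram with a tadpole is zero.
\item \emph{(IHX)} The three splittings of a four-valent vertex other than $v$, with the new edge first, sum to zero.
\end{enumerate}
\end{defn}

If a construction produces a pair with fewer than three hairs, or with $G-v$ disconnected, we read it as zero. Let $N$ multiply a diagram by the number of vertices other than $v$ minus the number of hairs. For a simple graph, this is the number of vertices other than $v$ which are not adjacent to it.

Let $SD$ be the sum, over all sets of three hairs of $D$, of the diagram in which these hairs end at a new vertex instead of the hub. The order of the edges is unchanged.

Let $D\Join D'$ be the following sum over all hairs $f$ of $D$ and $e$ of $D'$. Write the orientations as $f\wedge o$ and $e\wedge o'$. Detach $f$ and $e$ from the hubs, fuse them into one edge $f$, identify the hubs, and orient the result by $f\wedge o\wedge o'$.

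Both operations respect the relations. The operator $S$ raises $N$ by $4$, and $\Join$ adds $2$ to the sum of the values of $N$.

\begin{lem}\label{lem:slide}
Let $G$ be a simple graph which is trivalent away from a vertex $v$, with hairs $f_1,\ldots,f_h$, where $h\geq4$. Let $D_{ij}$ be obtained by attaching $f_i,f_j$ to a new vertex, joined to $v$ by a new first edge. Then $\sum_{i<j}D_{ij}=0$ in $\sD$.
\end{lem}

\begin{proof}
Fix $i$. Move the hub end of $f_i$ to a vertex $w\neq v$, apply the IHX relation at $w$, and sum over $w$. In each term, $f_i$ ends at a new vertex which subdivides an edge $f$ of $G$.

If $f$ is not a hair, the term occurs twice, once from each end of $f$. The two orientations differ by exchanging the halves of $f$, so the terms cancel. If $f=f_i$ there is a tadpole. If $f=f_j$ with $j\neq i$, the term is $-D_{ij}$. Hence $\sum_{j\neq i}D_{ij}=0$. Now sum over $i$.
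\end{proof}

\subsection{Two maps from cochains to diagrams}
Define $\beta,\theta:\sC\to\sD$ as follows. Put
\[ \beta G=\sum_v(G,v)\ ,\qquad\theta G=\sum_{v,e}(G\setminus e,v)\ . \]
The first sum is over vertices $v$ such that all other vertices are trivalent. In the second, $e$ joins $v$ to a four-valent vertex $w$, and all vertices except $v,w$ are trivalent. The edge $e$ is moved to the front before it is deleted.

\begin{prop}\label{prop:maps} The following identities hold.
\begin{enumerate}
\item[(i)] $\beta\delta=0$ and $\beta\nabla=0$.
\item[(ii)] $\theta\delta G=S\beta G$, if $G$ has no cut vertex.
\item[(iii)] $\theta\nabla G=N\beta G$.
\item[(iv)] $\theta(G\circ G')=(-1)^{|G|}\,\beta G\Join\beta G'$.
\end{enumerate}
\end{prop}

\begin{proof}
(i). In $\beta\delta G$, the terms whose new edge avoids the hub cancel by IHX. Those whose new edge is a hair cancel by Lemma \ref{lem:slide}. Every graph in $\nabla G$ has two vertices of valence $\geq4$.

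(ii). Let $n$ be the new edge in a term of $\theta\delta G$. If $n=e$, then $w$ carries three hairs of a hub of $G$, and these terms sum to $S\beta G$. If $n\neq e$, then $e$ is an edge of $G$, and we group the terms by the splitting of $G\setminus e$ which they induce.

Suppose that $n$ avoids $v$. Then $G\setminus e$ has exactly one four-valent vertex $u\neq v$. Each of its three splittings occurs once if $e$ does not meet $u$, and twice if it does, since $e$ may go to either end of $n$. These terms cancel by IHX. If $n$ meets $v$, its other end is trivalent, and the terms cancel by Lemma \ref{lem:slide} applied to $G\setminus e$.

(iii). Both ends of the added edge have valence $\geq4$. They must therefore be $v$ and $w$, and the added edge is $e$. There is one term for each vertex $w\neq v$ not adjacent to $v$.

(iv). Let $G'$ replace the vertex $x$ of $G$. At least three edges are reattached to vertices of $G'$, which already have valence $\geq3$. Hence $v$ lies in $G'$, and at most one of these edges ends elsewhere than at $v$. If none does, then removing $v$ disconnects the graph, and the term is zero. Otherwise one edge $f$ ends at $w$, and $e$ is a hair of $(G',v)$ at $w$. Deleting $e$ gives the term $(f,e)$ of $(G,x)\Join(G',v)$. The sign comes from moving $e$ past the edges of $G$.
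\end{proof}

\begin{thm}\label{thm:rec}
The elements $D(\omega)=\beta c(\omega)$ satisfy \eqref{rec}.
\end{thm}

\begin{proof}
Apply $\theta$ to \eqref{stokes}, and use (C1) and Proposition \ref{prop:maps}. Since $c(\omega')$ has $\deg\omega'+1$ edges, we obtain $SD(\omega)-ND(\omega)=-\sum D(\omega')\Join D(\omega'')$.
\end{proof}

\subsection{Hub cycles}
Let $\phi$ be a linear form on the part of $\sD$ with a given number of edges and loops. Define a chain $Z_\phi$ by $\langle Z_\phi,\Gamma\rangle=\phi(\beta\Gamma)$. It is a cycle by Proposition \ref{prop:maps}(i), and
\begin{equation}\label{Zphi}
I_{Z_\phi}(\omega)=\phi(D(\omega))\ .
\end{equation}

\begin{lem}\label{lem:hub}
Let $Z$ be a hub cycle with a given number of edges and loops. There is a rational linear form $\phi$ on $\sD$ such that $I_Z(\omega)=\phi(D(\omega))$ for all $\omega$.
\end{lem}

\begin{proof}
The numbers of edges and loops determine the largest valence $h$. Put $\phi(G,v)=\langle Z,G\rangle$ if $h\geq5$, and divide this by the number of vertices if $h=3$. Set $\phi=0$ on graphs which are not simple.

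Consider the IHX relation at a four-valent vertex $u$ of a graph $G$. If $G$ is not simple, the three terms already sum to zero in $\sC$. If it is simple, then $\langle Z,\delta G\rangle=0$. The terms of $\delta G$ which split the hub contain $u$ and a second vertex of valence $\geq4$, so they pair to zero with $Z$. Hence $\phi$ satisfies IHX. Finally, $\phi(\beta G)=\langle Z,G\rangle$ whenever $G$ has no cut vertex, which suffices by (C1).
\end{proof}

\section{Restriction to wheels and proof of Theorem \ref{thm:main}}\label{sec:wheel}

\subsection{The odd determinant}
Adjoin to an algebra of differential forms an odd element $J$, which anticommutes with odd forms and satisfies $J^2=1$. For a matrix $M=U+VJ$ put $\tau(M)=\tr V$. One checks that
\[ \tau(MM')=(-1)^{|M||M'|}\,\tau(M'M)\ . \]
If $M$ is even and $U$ is invertible, define $\qet\,M=\tau\log(U^{-1}M)$. The series for the logarithm is finite. Along a path of such matrices, the derivative of $\qet\,M$ is $\tau(M^{-1}\dot M)$. Scaling $V$ to zero therefore shows that
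\[ \qet(MM')=\qet\,M+\qet\,M'\ . \]

For an even form $f$, or a matrix of them, write $\hat f=f+\dd f\,J$. Then
\begin{equation}\label{qet}
\qet\,\hat\Lambda=\sum_{i\geq0}\frac{(-1)^i}{2i+1}\,\tr\big((\Lambda^{-1}\dd\Lambda)^{2i+1}\big)\ ,
\end{equation}
and $\qet\,\hat f=\dd f/f$ for an invertible even form $f$. If $f_1,\ldots,f_p$ are nowhere vanishing functions, induction on $p$ gives
\begin{equation}\label{fedosov}
\hat f_1\cdots\hat f_p=\widehat{f_1\cdots f_p}\;e^{\varpi}\ ,\qquad\varpi=-\sum_{i<i'}\frac{\dd f_i}{f_i}\wedge\frac{\dd f_{i'}}{f_{i'}}\ .
\end{equation}
Reversing the product replaces $\varpi$ by $-\varpi$. In particular $\hat f^{-1}=\widehat{1/f}$ and $\hat b\hat f\hat b=\widehat{b^2f}$.

\subsection{Products of canonical forms on a wheel}

\begin{prop}\label{prop:wheel}
On a wheel, every $\omega^{2a-1}$ is divisible by one and the same $1$-form. Hence $\omega_{\ua}$ vanishes on all wheels if $r\geq2$.
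\end{prop}

\begin{proof}
In the basis of triangles, the Laplacian $\Lambda$ of $W_n$ is a periodic tridiagonal matrix. Write $b_1,\ldots,b_{n-1}$ for the entries next to the diagonal, and $b_n$ for the corner entry. Let $T$ be the upper left block of $\hat\Lambda$ of size $n-1$, which is tridiagonal. By \eqref{fedosov}, Gaussian elimination on $T$ has pivots $\hat p_i$, where the $p_i$ are the ordinary pivots. So $\qet\,T=\sum\dd p_i/p_i$ is a $1$-form.

The last diagonal entry of $T^{-1}$ is $\hat p_{n-1}^{-1}$. Eliminating from the other end shows that the first is also of the form $\hat f$ for a function $f$. The two corner entries of $T^{-1}$ are, up to a common sign, the product
\[ \hat p_1^{-1}\,\hat b_1\,\hat p_2^{-1}\cdots\hat b_{n-2}\,\hat p_{n-1}^{-1} \]
and its reverse. The last row and column of $\hat\Lambda$ meet $T$ only through $\hat b_n$ and $\hat b_{n-1}$. By \eqref{fedosov}, the Schur complement of $T$ is therefore $\hat u$, where
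\[ u=A+B\cosh\varpi \]
for two functions $A,B$ and a closed $2$-form $\varpi$. Here $A+B>0$ is the last ordinary pivot. With $t=B/(A+B)$ we obtain
\[ \qet\,\hat\Lambda=\qet\,T+\frac{\dd u}{u}=(\hbox{a $1$-form})+\dd t\wedge\frac{\cosh\varpi-1}{1+t(\cosh\varpi-1)}\ . \]
By \eqref{qet}, each $\omega^{2a-1}$ is divisible by $\dd t$.
\end{proof}

Expanding the last fraction in powers of $\cosh\varpi-1$ explains the coefficients $c_{m,k}$ in the wheel integrand of \cite{BS}.

\subsection{Completing the proof}
The only simple diagrams with $N=0$ are the wheels $H_a=(W_a,\hbox{hub})$. By \eqref{wheel}, the part of $D(\omega^{2a-1})$ with $N=0$ is
\begin{equation}\label{initial}
\frac{I_{W_a}(\omega^{2a-1})}{2a}\,H_a=\frac12\binom{2a}{a}\zeta(a)\,H_a\ .
\end{equation}
For $a=3$, the factor $1/6$ comes from $4$ choices of hub and $24$ automorphisms. By Proposition \ref{prop:wheel}, the part of $D(\omega_{\ua})$ with $N=0$ vanishes if $r\geq2$.

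Induction on $r$ and on $N$ in \eqref{rec} now shows that $D(\omega_{\ua})$ is $\zeta(a_1)\cdots\zeta(a_r)$ times a rational element of $\sD$. Theorem \ref{thm:main} follows from Lemma \ref{lem:hub}. \qed

\section{Reduction to ribbon graphs}\label{sec:ribbon}

\subsection{Formal traces}
Consider words $U$ in letters of given parities. Form the supercommutative algebra on symbols $\tau(U)$, of parity $|U|+1$, subject to $\tau(UV)=(-1)^{|U||V|}\tau(VU)$. The empty word is allowed. For two odd letters $\xi,\xi'$, each occurring once, define an odd operator $E=E_{\xi\xi'}$ by
\begin{equation}\label{rules}
E\big(\tau(\xi U)\,\tau(\xi'V)\,R\big)=\tau(UV)\,R\ ,\qquad E\big(\tau(\xi U\xi'V)\,R\big)=2\,\tau(U)\,\tau(V)\,R\ .
\end{equation}
These rules are symmetric in $\xi$ and $\xi'$.

\begin{lem}
The operators attached to disjoint pairs of letters anticommute.
\end{lem}

\begin{proof}
Treat the four words which follow the four letters in their traces as new letters. In either order, the two operators produce a multiple of the same product of traces of these new letters. Indeed, each operator just exchanges the successors of its two letters.

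To compare the multiples, substitute for each letter a generic element $u+vJ$ of the same parity, with $u,v$ in a free supercommutative algebra, and let $\tau(u+vJ)=v$. The product of traces remains non-zero. If $\xi=\alpha+bJ$ and $\xi'=\alpha'+b'J$, direct calculation shows that \eqref{rules} is the action of $\partial_\alpha\partial_{b'}+\partial_{\alpha'}\partial_b$. These odd operators anticommute.
\end{proof}

\subsection{The weight of a diagram}
Let $Y$ be an even letter and put $\psi_i=\tau(Y^i)$, which is odd. Give each half-edge of a diagram its own odd letter. Assign to each half-edge $\xi$ at the hub the factor $\tau(\xi Y)$. Assign to every other vertex the factor
\[ s(\xi_1,\xi_2,\xi_3)=\tau(\xi_1\xi_2\xi_3)+\tau(\xi_1\xi_3\xi_2)\ , \]
which is even and symmetric. If the edges are $e_1,\ldots,e_n$ in order, let $\rho(D)$ be $E_{e_1}\cdots E_{e_n}$ applied to the product of all these factors. It is a polynomial in the $\psi_i$. In each monomial the indices sum to the number of hairs.

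\begin{lem}\label{lem:rho}
The map $\rho$ is well defined on $\sD$, and $\rho(H_a)=\pm2\,a!\,[k^a]\,\Psi(k)\Psi(-k)$.
\end{lem}

Here and below, square brackets extract a coefficient.

\begin{proof}
Contracting an edge between two trivalent vertices gives $\tau((\xi_1\xi_2+\xi_2\xi_1)(\xi_3\xi_4+\xi_4\xi_3))$. The sum over the three splittings is half the symmetrisation of $\tau(\xi_1\xi_2\xi_3\xi_4)$. It vanishes because rotation changes the sign.

Contracting a tadpole gives $4\psi_0\tau(\xi)$. The edge carrying $\xi$ is not a hair, as $G-v$ is connected and there are at least three hairs. Contracting it gives a factor $\tau(\xi'\xi''+\xi''\xi')=0$.

A rim vertex of $H_a$, with its hair contracted, gives $-\tau(\xi\,\mathrm{ad}_Y\xi')$. Contracting all rim edges but one gives $\pm\tau(\xi\,\mathrm{ad}_Y^a\xi')$. The last edge gives $\pm2\sum_i(-1)^i\binom ai\psi_i\psi_{a-i}$.
\end{proof}

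Let $\Theta$ be the derivation with $\Theta\psi_p=2\binom p3\psi_{p-3}$. With left derivatives $\partial_p=\partial/\partial\psi_p$, put
\[ F\Join F'=\sum_{p,q\geq1}pq\;\psi_{p+q-2}\;\partial_pF\;\partial_qF'\ . \]
Then $\Theta\Psi(k)=\frac13k^3\Psi(k)$ and $\Psi(k)\Join\Psi(l)=kl\,\Psi(k+l)$.

\begin{prop}\label{prop:rho}
We have $\rho(D\Join D')=\rho(D)\Join\rho(D')$. If $SD$ has at least three hairs, then $\rho(SD)$ is obtained by applying $\Theta+\Theta'$ to $\rho(D)$, where $\Theta'$ lowers the degree in the $\psi_i$ by two.
\end{prop}

\begin{proof}
Contracting a hair acts as an odd derivation $\iota$, with $\iota\,\tau(U\xi V)=(-1)^{|U|}\tau(UYV)$. Each letter $Y$ in $\rho(D)$ thus belongs to a definite hair. Leaving one hair uncontracted, and summing over the choice of hair, gives
\[ \sum_pp\,\tau(\xi Y^{p-1})\,\partial_p\rho(D)\ . \]
The first rule in \eqref{rules} now proves the formula for $\Join$.

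For $S$, leave three hairs $\xi_1,\xi_2,\xi_3$ uncontracted. We compare the effect of $\iota_1\iota_2\iota_3$ with that of multiplying by $s(\xi_1',\xi_2',\xi_3')$ and applying $E_1E_2E_3$. There are three cases.

\emph{One trace.} On $\tau(\xi_1Y^a\xi_2Y^b\xi_3Y^c)$, with $p=a+b+c+3$, the first operation gives $-\psi_p$. The second gives $-2\psi_{p-3}+4\psi_a\psi_b\psi_c$. The cubic terms sum to zero over $a+b+c=p-3$. There are $\binom p3$ triples of hairs, so we obtain $\Theta$.

\emph{Two traces.} On $\tau(\xi_1Y^a\xi_2Y^b)\,\tau(\xi_3Y^c)$, with $p=a+b+2$ and $q=c+1$, the first operation gives $\psi_p\psi_q$. The second gives $2(\psi_a\psi_{b+c}+\psi_b\psi_{a+c})$. Sum over all choices of hairs, including those with the roles of the two traces exchanged. With $n=p+q-3$, the total is
\[ 2pq\Big(\sum_{a=0}^{p-2}\psi_a\psi_{n-a}-\sum_{a=0}^{q-2}\psi_a\psi_{n-a}\Big)=2pq\sum_{a=0}^n\psi_a\psi_{n-a}=0\ . \]

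\emph{Three traces.} The three traces merge into one. These terms define $\Theta'$.
\end{proof}

\subsection{A generating function for the integrals}
For a finite ordered set $I$, define series $F_I^{(j)}$ in variables $k_i$, $i\in I$, as follows. For a singleton put $F^{(0)}_{\{i\}}=\Psi(k_i)\Psi(-k_i)$, and $F_{\{i\}}^{(j)}=0$ for $j\neq0$. For $|I|\geq2$, put $F_I^{(-1)}=0$ and
\begin{equation}\label{Frec}
(4j+2|I|-2)\,F_I^{(j)}=\Theta F_I^{(j-1)}+\sum_{I=I'\sqcup I''}\ \sum_{j=j'+j''}\varepsilon(I',I'')\,F_{I'}^{(j')}\Join F_{I''}^{(j'')}\ .
\end{equation}
Here $I',I''$ are non-empty and $\varepsilon$ is the sign of the shuffle. Exchanging $I'$ and $I''$ does not change a summand.

\begin{thm}\label{thm:gen}
The polynomial $\rho(D(\omega_{\ua}))$ has degree at most $r+1$ in the $\psi_i$. Its part of degree $r+1$ comes from diagrams with $N=4j+2r-2$, $j\geq0$, and these contribute
\[ \pm\prod_{i=1}^r\frac{(2a_i)!}{a_i!}\,\zeta(a_i)\ \cdot\ [k_1^{a_1}\cdots k_r^{a_r}]\,F^{(j)}_{\{1,\ldots,r\}}\ . \]
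\end{thm}

\begin{proof}
Apply $\rho$ to \eqref{rec} and use Proposition \ref{prop:rho}. The initial condition is given by \eqref{initial}, Lemma \ref{lem:rho} and Proposition \ref{prop:wheel}. For $r=1$ there are no further terms of degree two, since $\Theta(\Psi(k)\Psi(-k))=0$. For $r\geq2$, the part of degree $r+1$ satisfies \eqref{Frec}. Discarding diagrams with fewer than three hairs does not affect it, because a monomial of degree $\geq3$ involves at least three hairs.
\end{proof}

\section{Non-vanishing of the integrals}\label{sec:solve}

Write $\Delta$ for the Vandermonde determinant. The coefficient of $\psi_{d_0}\cdots\psi_{d_r}$ in $\Psi(K_0)\cdots\Psi(K_r)$ is $\det(K_i^{d_j})/(d_0!\cdots d_r!)$. Put
\[ f_j=\frac{j!}{(2j+1)!}\ ,\qquad\hbox{so that}\qquad f_0=1\ ,\quad(4j+2)f_j=f_{j-1}\ . \]

\subsection{Two factors}
Let $Z_{j,M}=Z_\phi$, where $\phi$ is the coefficient of $\psi_0\psi_1\psi_M$ in $\rho$, on diagrams with $N=4j+2$. It has $2j+2+M$ loops and degree $2j+1$.

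\begin{prop}\label{prop:two}
With $j,M$ as in Theorem \ref{thm:two}, the integral of $\omega^{2m-1}\wedge\omega^{2n-1}$ over $Z_{j,M}$ lies in $\QQ^\times\zeta(m)\zeta(n)$. For $n\geq2m-1$ it is given by \eqref{two}.
\end{prop}

\begin{proof}
Write $k,l$ for the two variables. By \eqref{Frec}, the part of $F^{(j)}_{\{1,2\}}$ which is odd in both is the corresponding part of
\[ 4f_j\,(kl)^{j+1}(k+l)^j\,\Psi(k+l)\Psi(-k)\Psi(-l)\ . \]
Here we used $(k+l)^3-k^3-l^3=3kl(k+l)$. Let $P_M$ be the determinant with rows $(1,K,K^M)$, for $K=k+l,-k,-l$. By \eqref{Zphi} and Theorem \ref{thm:gen}, the integral is
\[ \pm\frac{(2m)!\,(2n)!}{m!\,n!}\,\zeta(m)\zeta(n)\cdot\frac{4f_j}{M!}\cdot q\ ,\qquad q=[k^{m-1-j}\,l^{\,n-1-j}]\,(k+l)^jP_M\ . \]

Suppose that $n\geq2m-1$, so that $j=m-2$. Since $M\geq2$ is even, $P_M=-2-(M+1)k+O(k^2)$ at $l=1$. Hence $q=-(M+1)-2(m-2)=-n$, which gives \eqref{two}.

Suppose that $n<2m-1$. Then $M\in\{2,4,6\}$, and $(k+l)^jP_M=\pm(k-l)Q$, where
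\[ Q=(2k^2+5kl+2l^2)\,(k+l)^j\,(k^2+kl+l^2)^{M/2-1}\ . \]
The coefficients of $Q$ are symmetric and increase strictly up to the middle. Indeed, the first factor has this property, and by the Clebsch--Gordan rule it is preserved on multiplying by $k+l$ or by $k^2+kl+l^2$. Thus only the middle coefficient of $(k-l)Q$ vanishes. As $m<n$, we have $q\neq0$.
\end{proof}

\subsection{Any number of factors}

\begin{prop}\label{prop:many}
Under the hypotheses of Theorem \ref{thm:classes}, with at most $r-1$ exceptional values of $a_r$, there is a hub cycle $Z$ with $a_r+\binom r2$ loops such that $I_Z(\omega_{\ua})\in\QQ^\times\zeta(a_1)\cdots\zeta(a_r)$.
\end{prop}

\begin{proof}
Put $s=r-1$ and $A=a_1+\ldots+a_s$, and define
\[ j=A-2s-\binom s2\ ,\qquad M=a_r-2A+s^2+2s\ . \]
The hypotheses give $a_1\geq s+1$, $j\geq0$ and $M>2s$. Also $M+s$ is odd. Let $Z=Z_\phi$, where $\phi$ is the coefficient of $\psi_0\psi_1\cdots\psi_s\psi_M$ in $\rho$, on diagrams with $N=4j+2s$. These diagrams have $\deg\omega_{\ua}+1$ edges and $a_r+\binom r2$ loops.

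Move the last index to the front, call it $0$, and call its variable $\kappa$. This only changes a sign. By Theorem \ref{thm:gen} we must show that
\[ R(M)=0!\,1!\cdots s!\,M!\ [\psi_0\cdots\psi_s\psi_M]\,[\kappa^{a_r}k_1^{a_1}\cdots k_s^{a_s}]\,F^{(j)}_{\{0,\ldots,s\}} \]
is non-zero. We shall prove that it is a polynomial in $M$ of degree exactly $s$, which gives the bound on the number of exceptions.

\emph{Step 1: the shape of the terms.}
By \eqref{Frec}, each $F_I^{(i)}$ is a sum of terms $P\,\Psi(K_0)\cdots\Psi(K_{|I|})$. Here $P$ is a homogeneous polynomial of degree $2(|I|-1)+3i$. The $K$'s are linear forms, and each variable occurs in exactly two of them, with coefficients $1$ and $-1$. Indeed, $\Theta$ multiplies $P$ by $\frac13\sum K^3$, and $\Join$ replaces two forms $K,K'$ by $K+K'$ and multiplies $P$ by $\pm KK'$.

By homogeneity we may set $\kappa=1$. The \emph{order} of a polynomial will be its order of vanishing at $k_1=\ldots=k_s=0$. Call a form $K$ \emph{large} if it contains $\kappa$, and \emph{small} otherwise.

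\emph{Step 2: the terms of lowest order.}
Let $T\subset\{1,\ldots,s\}$ and write $k_T=\sum_{t\in T}k_t$. We claim that in $F^{(i)}_{\{0\}\cup T}$ every $P$ has order at least $|T|+i$.

The multiplier $\frac13\sum K^3$ has order at least one, since the terms $\kappa^3$ cancel. Now consider a product with $F_{I''}^{(i'')}$ in \eqref{Frec}, where $0\notin I''$. By induction its order is at least
\[ |T|+i+(|I''|-1)+2i''\ , \]
and it is larger by one if the form $K$ taken from the other factor is small. This proves the claim. It also shows that the lowest order arises only by joining singletons to the two large forms.

Joining $\Psi(k_t)\Psi(-k_t)$ through its first factor replaces a large form $K$ by $K+k_t$. It multiplies $P$ by $k_tK$, whose lowest term is $\pm k_t$, and appends the factor $\Psi(-k_t)$. Joining through the second factor gives minus the same expression with $k_t$ replaced by $-k_t$. Since all $a_t$ are odd, the two choices contribute equally to $R(M)$. We keep the first, and multiply by $2^s$ at the end.

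The large forms are then $1+k_L$ and $-1+k_{T\setminus L}$, for some $L\subset T$. The lowest term of $\frac13\sum K^3$ is $k_T$. The terms of lowest order are therefore
\begin{equation}\label{lowest}
p_T^{(i)}\sum_{L\subset T}(-1)^{|T\setminus L|}\,\Psi(1+k_L)\,\Psi(-1+k_{T\setminus L})\prod_{t\in T}\Psi(-k_t)\ ,
\end{equation}
where $p_\emptyset^{(0)}=1$ and
\[ (4i+2|T|)\,p_T^{(i)}=k_T\,p_T^{(i-1)}+2\sum_{t\in T}k_t\,p^{(i)}_{T\setminus t}\ . \]
The solution factorises. Put $f(k)=\sum_{i\geq0}f_ik^{i+1}$. By the Leibniz rule and $(4i+2)f_i=f_{i-1}$, the polynomial $p_T^{(i)}$ is the part of degree $|T|+i$ of $\prod_{t\in T}f(k_t)$.

\emph{Step 3: dependence on $M$.}
Now take $T=\{1,\ldots,s\}$ and $i=j$. Expand the determinant which extracts $\psi_0\cdots\psi_s\psi_M$ along its last column. Then $R(M)$ is the coefficient of $k_1^{a_1}\cdots k_s^{a_s}$ in a sum of terms
\[ \pm P\cdot K^M\cdot\Delta(\hbox{the other forms})\ , \]
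in which $P$ and the forms do not depend on $M$. If $K$ is small, the order is at least $s+j+M+\binom{s-1}2>A$, and the term does not contribute.

If $K$ is large, then $P\Delta$ has order at least $s+j+\binom s2=A-s$. So only terms of order $\leq s$ in the binomial expansion of $K^M$ are used. The parity of $M$ is fixed, so $R(M)$ is a polynomial in $M$ of degree at most $s$. Its coefficient of $M^s$ involves only the lowest terms of $P$ and $\Delta$, and hence only \eqref{lowest}.

\emph{Step 4: the leading coefficient.}
Since $M+s$ is odd, the two large forms in the term $L$ of \eqref{lowest} contribute
\[ \pm\Delta(k_1,\ldots,k_s)\,\big((1+k_L)^M+(1-k_{T\setminus L})^M\big)\ , \]
with a sign independent of $L$. Inclusion and exclusion give
\[ \sum_L(-1)^{|T\setminus L|}\,k_L^s=\sum_L(-1)^{|T\setminus L|}\,(-k_{T\setminus L})^s=s!\,k_1\cdots k_s\ . \]
The coefficient of $M^s$ in $R(M)$ is therefore
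\[ \pm2^{s+1}\,[k_1^{a_1}\cdots k_s^{a_s}]\ \Delta(k_1,\ldots,k_s)\prod_{t=1}^sk_tf(k_t)=\pm2^{s+1}\det\big(f_{a_t-2-d}\big)_{1\leq t\leq s,\ 0\leq d\leq s-1}\ . \]
For $n\geq d$, the ratio $f_{n-d}/f_n=(4n+2)(4n-2)\cdots(4n+6-4d)$ is a polynomial in $n$ of degree $d$, with leading coefficient $4^d$. Since $a_t-2\geq s-1$, the determinant equals
\[ 4^{\binom s2}\ \prod_{t=1}^sf_{a_t-2}\ \prod_{t<t'}(a_{t'}-a_t)\ , \]
which is not zero.
\end{proof}

\begin{thebibliography}{KWZ17b}

\bibitem[Bar10]{Bar} S. Barannikov, \emph{Noncommutative Batalin--Vilkovisky geometry and matrix integrals}, C. R. Math. Acad. Sci. Paris 348 (2010), 359--362.

\bibitem[BL82]{BL} J. Bernstein and D. Leites, \emph{The superalgebra $Q(n)$, the odd trace and the odd determinant}, C. R. Acad. Bulgare Sci. 35 (1982), 285--286.

\bibitem[BN95]{BN} D. Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995), 423--472.

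\bibitem[BPP26]{BPP} F. Brown, E. Panzer and J.-L. Portner, \emph{The motivic Lie algebra embeds into the cohomology of the general linear group}, arXiv:2607.29671.

\bibitem[Bro21]{Br} F. Brown, \emph{Invariant differential forms on complexes of graphs and Feynman integrals}, SIGMA 17 (2021), Paper No. 103.

\bibitem[BS24]{BS} F. Brown and O. Schnetz, \emph{The wheel classes in the locally finite homology of $\mathrm{GL}_n(\mathbb{Z})$, canonical integrals and zeta values}, arXiv:2402.06757.

\bibitem[CGP21]{CGP} M. Chan, S. Galatius and S. Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\mathcal{M}_g$}, J. Amer. Math. Soc. 34 (2021), 565--594.

\bibitem[Kon93]{Kon} M. Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars, 1990--1992, Birkh\"auser, 1993, 173--187.

\bibitem[KWZ17a]{KWZ} A. Khoroshkin, T. Willwacher and M. \v{Z}ivkovi\'c, \emph{Differentials on graph complexes}, Adv. Math. 307 (2017), 1184--1214.

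\bibitem[KWZ17b]{KWZ2} A. Khoroshkin, T. Willwacher and M. \v{Z}ivkovi\'c, \emph{Differentials on graph complexes II: hairy graphs}, Lett. Math. Phys. 107 (2017), 1781--1797.

\bibitem[PW26]{PW} P. Patzt and T. Willwacher, \emph{The graph complex and the homology of the general linear groups revisited}, arXiv:2610.12263.

\bibitem[Vog11]{Vog} P. Vogel, \emph{Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra 215 (2011), 1292--1339.

\bibitem[Wil15]{Wil} T. Willwacher, \emph{M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015), 671--760.

\bibitem[Wil25a]{WilTri} T. Willwacher, \emph{The triconnected Kontsevich graph complex}, arXiv:2503.17131.

\bibitem[Wil25b]{Wil11} T. Willwacher, \emph{The 11-loop graph cohomology}, arXiv:2508.13724.

\bibitem[\v{Z}iv16]{Ziv} M. \v{Z}ivkovi\'c, \emph{Differentials on graph complexes III: deleting a vertex}, arXiv:1602.08316.

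\end{thebibliography}

\end{document}
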